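\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\F}{\mathbb F}
\newcommand{\g}{\mathfrak g}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\ot}{\otimes}
\newcommand{\eps}{\varepsilon}
\newcommand{\sv}{\mathsf v}
\newcommand{\su}{\mathsf u}
\newcommand{\ccap}{\mathrm{cap}}
\newcommand{\ccup}{\mathrm{cup}}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Inv}{Inv}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Up}{Up}
\DeclareMathOperator{\Dn}{Down}

\begin{document}
\title{Spiders for all simple Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The spider of a simple Lie algebra $\g$ is the category of tensor products of
fundamental representations of $U_q(\g)$. We give a finite presentation of it
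for every $\g$ and every $q$ that is not a root of unity, which answers a
question of Kuperberg. Presentations were known in types $A$, $B$, $C$, and
$G_2$; types $D$, $E$, and $F_4$ are new. Besides crossings, cups, and caps,
there is one generator for each node of the Dynkin diagram, and all
coefficients in the relations are given by closed formulas in the root system.
We also show that, once enough vertices are admitted, every relation in a
spider follows from relations on three strands.
\end{abstract}
\maketitle

\section{Introduction}

Invariant theory traditionally seeks two theorems about a group and a family
of its representations. The first lists basic invariant tensors from which
all others can be built, and the second lists the relations among them. For
the quantum group $U_q(\g)$ of a simple Lie algebra, the natural family
consists of the fundamental representations $V_1,\ldots,V_r$. The spaces
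$$\Inv(V_{s_1}\ot V_{s_2}\ot\cdots\ot V_{s_n}),$$
together with tensor product, cyclic permutation, and contraction, form what
Kuperberg \cite{K} called a \emph{spider}. The same information is carried by
the monoidal category of these tensor products, with its duality. Kuperberg
presented the spiders of $A_2$, $B_2$, and $G_2$ by generators and relations,
and his main open problem was to do so in higher rank.

In this paper, we solve that problem for all $\g$ at once. The only
generators other than crossings, cups, and caps are vertices
$$\tau_i:\bigotimes_{j\ne i}V_j^{\ot-\langle\alpha_i,\alpha_j^\vee\rangle}
\longrightarrow V_i\ot V_i,$$
one for each simple root. The relations are (R1)--(R6) of
Section~\ref{scomb}, and Theorem~\ref{thmain} says that they are complete.
The proof does not use the classification of root systems, and it has two
parts. In Section~\ref{stether} we rebuild the vectors of each representation
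out of webs, and deduce that the relations account for every identity between
webs of bounded width. In Section~\ref{sthree} we show that identities of
bounded width imply all others. This second result, Theorem~\ref{ththree},
also reduces the completeness of other proposed presentations to a check on
three strands.

The presentation has two drawbacks compared with the rank 2 spiders. One
relation, although explicit, concerns a single clasp on a very large number of
strands. Also, we do not obtain analogues of the non-elliptic bases.

Kuperberg's problem was solved in type $A$ by Cautis, Kamnitzer, and Morrison
\cite{CKM}, in type $C$ by Bodish, Elias, Rose, and Tatham \cite{BERT}, and
recently in type $B$ by Bodish, Elias, and Rose \cite{BER}. Their
presentations are planar and more economical than ours. Bodish and Wu
\cite{BW} treated the orthogonal groups, which lack the spin representations,
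and Savage and Westbury \cite{SW} found a diagram category with a full functor
to the representations of $F_4$. Etingof and Neshveyev \cite{EN} have a
general method for finding generating morphisms, and Alqady, He, and
Tubbenhauer \cite{AHT} presented the categories of crystals, the case $q=0$,
in all types. To our knowledge, no complete presentation was known for $D_n$
with $n\ge4$, $E_6$, $E_7$, $E_8$, or $F_4$.

We borrow two ideas. Kazhdan and Lusztig \cite{KL} recovered the action of a
quantum group from the maps
$V(\lambda+\mu-\alpha_i)\to V(\lambda)\ot V(\mu)$ in a category already known
to be semisimple; see also Neshveyev and Tuset \cite{NT}.
Section~\ref{stether} adapts their construction to a category known only by a
presentation. In Section~\ref{sthree} we filter webs by the weights through
which they factor, as in the cut paths of \cite{K} and the light ladders of
Elias \cite{E}.

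\section{The algebraic spider}
\label{salg}

Let $\g$ have simple roots $\alpha_i$ and fundamental weights $\omega_i$,
for $1\le i\le r$, and let $\rho=\sum\omega_i$. Short roots have
$(\alpha,\alpha)=2$. Write $\mu\preceq\lambda$ if $\lambda-\mu$ is a sum of
simple roots, and define $j^*$ by $\omega_{j^*}=-w_0\omega_j$. Let $\F$ be a
field of characteristic 0 and let $q\in\F^\times$ not be a root of unity.
Assume that a root of $q$ is fixed in $\F$ so that $q^{(\lambda,\mu)}$ is
defined for all weights. Put $q_i=q^{(\alpha_i,\omega_i)}$ and
$$C(\lambda)=(\lambda,\lambda+2\rho),\qquad
\kappa(\lambda)=q^{-C(\lambda)}\prod_{\alpha>0}
\frac{q^{(\lambda+\rho,\alpha)}-q^{-(\lambda+\rho,\alpha)}}
{q^{(\rho,\alpha)}-q^{-(\rho,\alpha)}}.$$
For dominant weights we have $\kappa(\lambda)\ne0$, and
$C(\nu)<C(\lambda)$ if $\nu\prec\lambda$, and $C(\nu)>0$ if $\nu\ne0$.

We give $U_q(\g)$ the coproduct
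$$\Delta E_i=E_i\ot K_i+1\ot E_i,\qquad
\Delta F_i=F_i\ot1+K_i^{-1}\ot F_i.$$
Modules are finite-dimensional and graded by weights, with $K_i$ acting by
$q^{(\alpha_i,\mu)}$ in weight $\mu$. We use the following standard facts
\cite{APW,CP,J}.

\begin{itemize}
\item[(A1)] Every module is a direct sum of irreducibles $V(\lambda)$, which
have the classical characters. Over the free algebra on the $F_i$, the module
$V(\lambda)$ is generated by a highest weight vector $v$. Its defining
relations are $F_i^{\langle\lambda,\alpha_i^\vee\rangle+1}v=0$ and the
vanishing, on all vectors, of the Serre elements
$$S_{ij}=\sum_{k=0}^{p}(-1)^k\genfrac[]{0pt}{}{p}{k}_{q_i}
F_i^{p-k}F_jF_i^k,\qquad i\ne j,\quad
p=1-\langle\alpha_j,\alpha_i^\vee\rangle.$$
Before the Serre relations are imposed, one has
$\Delta S_{ij}=S_{ij}\ot1+K_i^{-p}K_j^{-1}\ot S_{ij}$.

\item[(A2)] Modules form a ribbon category. The braiding $\beta$ first
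applies an element
$1+\sum_i(q_i-q_i^{-1})E_i\ot F_i+\cdots$ of
$\prod_\nu U^+_\nu\ot U^-_{-\nu}$, and then applies
$y\ot z\mapsto q^{(\wt y,\wt z)}z\ot y$. The twist acts on $V(\lambda)$ by
$q^{C(\lambda)}$. For $V(\lambda)$ or its dual, coevaluation followed by
$\beta$ and evaluation is the scalar $\kappa(\lambda)$.
\end{itemize}

A \emph{word} is a string $s=s_1\ldots s_n$ in the letters $1,\ldots,r$. Its
dual is $s^*=s_n^*\ldots s_1^*$, and its weight is $\wt s=\sum\omega_{s_k}$.
Inside the bilinear form we abbreviate $\wt s$ to $s$. Define the \emph{size}
of $s$, and a constant $h$, by
$$|s|=\sum_{\alpha>0}\langle\wt s,\alpha^\vee\rangle,\qquad h=\max_j|j|.$$
If $\wt s=\sum n_i\alpha_i$, then $n_i\ge0$ and $|s|=2\sum n_i$.

Let $V_i=V(\omega_i)$ have highest weight vector $v_i$, and let $u_i=F_iv_i$.
Put $V_s=\bigotimes V_{s_k}$ and $v_s=\bigotimes v_{s_k}$. Let $v_s^*$ be the
functional that is 1 on $v_s$ and 0 on the other weight spaces. The
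\emph{algebraic spider} $\cA$ is the category whose objects are words and
whose morphisms are module maps $V_s\to V_t$.

The \emph{leading term} of a module map $w:V_a\to V_b\ot V_s$ is
$$\eps(w)=(v_b^*\ot1)\,w(v_a)\in V_s.$$
The formula for $\Delta F_i$ gives
\begin{equation}
(v_b^*\ot1)\,w(F_iv_a)=q^{-(\alpha_i,b)}F_i\,\eps(w).\label{elead}
\end{equation}
A module map $V(\lambda)\to V(\lambda)\ot V_s$ is determined by its leading
term. Indeed, in the image of the highest weight vector, a non-zero component
of maximal weight in the first factor is killed by every $E_i\ot K_i$, so that
weight is $\lambda$.

\section{The combinatorial spiders}
\label{scomb}

Consider the free $\F$-linear, strict, braided monoidal category on objects
$1,\ldots,r$ and morphisms
$$\tau_i:N_i\to ii,\qquad \ccap_j:jj^*\to\emptyset,\qquad
\ccup_j:\emptyset\to j^*j.$$
Here $N_i$ is the non-decreasing word of weight $2\omega_i-\alpha_i$. It
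lists the neighbors $j$ of $i$ in the Dynkin diagram, each
$-\langle\alpha_i,\alpha_j^\vee\rangle$ times. For example, the $E_8$ spider
has three trivalent vertices, four tetravalent ones, and one pentavalent one.

Denote the braiding by $\beta$. A \emph{crossing} is one of the rescaled
morphisms
$$c=q^{-(\omega_i,\omega_j)}\beta_{i,j}:ij\to ji$$
or its inverse, and $\sigma_p$ is $c$ applied to strands $p$ and $p+1$. A
\emph{web} is a composition of generators and crossings, each tensored with
identities. Its \emph{slices} are the words through which the composition
passes, including the source and the target. A \emph{braid} is a web made
only of these rescaled crossings.

Nesting gives $\ccap_b:bb^*\to\emptyset$ and $\ccup_b:\emptyset\to b^*b$ for
any word $b$. The \emph{closure} of $w:b\to bs$ is
$$\cl(w)=(\ccap_b\,\beta_{b^*,b}\ot1_s)(1_{b^*}\ot w)\,\ccup_b
:\emptyset\to s.$$

\subsection{Clasps and ladders}

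Let $s$ have weight $\lambda$, and let $\theta_s$ be $q^{C(\lambda)}$ times
the positive full twist braid on $s$. Define
$$P_s=\prod_{\nu\prec\lambda}
\frac{\theta_s-q^{C(\nu)}}{q^{C(\lambda)}-q^{C(\nu)}},\qquad
Q_j=\prod_{0\ne\nu\preceq\omega_j+\omega_{j^*}}
\frac{\theta_{jj^*}-q^{C(\nu)}}{1-q^{C(\nu)}},$$
where $\nu$ runs over dominant weights. If $s$ and $t$ have the same weight,
the \emph{clasp} $P:s\to t$ is $P_tg$, where $g:s\to t$ is the positive braid
with the fewest crossings. Thus a clasp is a linear combination of braids
whose coefficients add up to 1. We do not assume that it is idempotent.

For each $j$ we need one more morphism, the \emph{ladder} $L_j$. Start with
$\mu=\omega_j$. While possible, take the least $i$ with
$p=\langle\mu,\alpha_i^\vee\rangle>0$, record $p$ copies of $i$, and replace
$\mu$ by $\mu-p\alpha_i$. This ends at $\mu=-\omega_{j^*}$. For the recorded
sequence $i_1,\ldots,i_n$, the vector $F_{i_n}\cdots F_{i_1}v_j$ is a non-zero
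lowest weight vector. Define $\ell_k:a_k\to b_kj$ by $\ell_0=1_j$ and
\begin{equation}
\ell_k=(1_i\ot\ell_{k-1}P)(\tau_i\ot1_{a'}),\qquad i=i_k.\label{eladder}
\end{equation}
Here $a'$ is $a_{k-1}$ with its first $i$ deleted, $P$ is the clasp
$ia'\to a_{k-1}$, and $a_k=N_ia'$, $b_k=ib_{k-1}$. The letter $i$ is always
available: at the start of a run of $p$ copies of $i$, the source has weight
$\mu$ plus a dominant weight, so it contains $i$ at least $p$ times. Put
$L_j=\ell_n$. The words $a_nj^*$ and $b_n$ have the same weight.

\subsection{The relations}

Fix any integer $M>2h(h+3)$, and let $m=1^M2^M\ldots r^M$. The
\emph{combinatorial spider} $\cS$ is the quotient of the free category by the
following relations, for all $i$ and $j$:
\begin{gather}
(\ccap_j\ot1)(1\ot\ccup_j)=1_j,\qquad
(1\ot\ccap_j)(\ccup_j\ot1)=1_{j^*},\tag{R1}\\
\ccap_j\,\beta\,\ccup_j=\kappa(\omega_j),\qquad
\beta\,\ccup_j\,\ccap_j=\kappa(\omega_j)\,Q_j,\tag{R2}\\
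\tau_iP=\tau_i,\qquad c\,\tau_i=-q_i^{-2}\tau_i,\tag{R3}\\
\begin{gathered}
(1-\sigma_1+\sigma_2\sigma_1)(1_i\ot\tau_i)P=0,\\
(\sigma_2^2-1)(\tau_i\ot1_j)P=0\quad(j\ne i),
\end{gathered}\tag{R4}\\
P\,(1\ot\ccap_j)(L_j\ot1_{j^*})=P,\tag{R5}\\
gP_m=P_m,\qquad\cl(P_m)=\kappa(M\rho).\tag{R6}
\end{gather}
In (R6), $g$ runs over the crossings of adjacent equal letters of $m$ and the
standard generators of the pure braid group. These generate all braids
$m\to m$.

The list is finite. So is the list of braiding axioms, which amount to the
second and third Reidemeister moves and to sliding a strand over or under each
generator. Hence $\cS$ is a finitely presented monoidal category.

For $A_1$, the word $N_1$ is empty, (R5) says that $\tau_1=\ccup_1$, and (R4)
is the Kauffman bracket relation with one endpoint turned around. In general,
(R4) is a Pl\"ucker relation, (R5) fixes the scale of the caps relative to the
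vertices, and (R6) says that one clasp behaves like a Jones--Wenzl idempotent.

\section{The morphism to the algebraic spider}
\label{smor}

\begin{theorem}\label{thmain}
For every simple Lie algebra $\g$, there is an isomorphism of braided monoidal
categories $\Phi:\cS\to\cA$ which is the identity on words. It sends cups and
caps to duality maps and $\theta_s$ to the ribbon twist.
\end{theorem}

Since join, rotation, and stitch are built from tensor product, duality,
braiding, and twist, $\Phi$ is in particular an isomorphism of spiders. In
this section we construct $\Phi$. We show that it is bijective at the end of
Section~\ref{sthree}.

Let $\Phi$ send $\beta$ to the braiding of (A2). Then a braid $s\to t$ sends
$v_s$ to $v_t$, and $\Phi(\theta_s)$ is the twist. Therefore $\Phi(P_s)$ is
the projection onto the summand generated by $v_s$, and $\Phi(Q_j)$ is the
projection onto the unique trivial summand of $V_j\ot V_{j^*}$.

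The vector
$$\xi=v_i\ot u_i-q_i^{-1}u_i\ot v_i$$
has weight $2\omega_i-\alpha_i$ and is killed by all $E_j$. Let
$\Phi(\tau_i)$ send $v_{N_i}$ to $\xi$ and kill the other summands of
$V_{N_i}$. By (A2),
\begin{align*}
c(v_j\ot u_i)&=q_i^{-\delta_{ij}}u_i\ot v_j,\\
c(u_i\ot v_j)&=q_i^{-\delta_{ij}}v_j\ot u_i
+\delta_{ij}(1-q_i^{-2})\,u_i\ot v_i.
\end{align*}
It follows that $c\xi=-q_i^{-2}\xi$, that $\sigma_2^2$ fixes $\xi\ot v_j$ for
$j\ne i$, and that
$$\sigma_1(v_i\ot\xi)=v_i\ot\xi+q_i^{-1}\xi\ot v_i,\qquad
\sigma_2\sigma_1(v_i\ot\xi)=q_i^{-1}\xi\ot v_i.$$
This proves (R3). It also proves (R4), which, because of the clasp, need only
be tested on the highest weight vector.

In \eqref{eladder}, the vector $\Phi(P)(u_i\ot v_{a'})$ is a multiple of
$F_iv_{a_{k-1}}$ by its weight. It is non-zero because $E_i$ does not kill
it. By \eqref{elead}, the leading term of $\Phi(\ell_k)$ is then a non-zero
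multiple of $F_i$ applied to that of $\Phi(\ell_{k-1})$. Hence
$\eps(\Phi L_j)$ is a non-zero lowest weight vector of $V_j$. Let
$\Phi(\ccap_j)$ be the unique invariant pairing with value 1 on
$\eps(\Phi L_j)\ot v_{j^*}$. Then (R5) holds, since both sides are multiples
of $\Phi(P)$ with leading term 1. Define $\Phi(\ccup_j)$ by (R1). Relations
(R2) and (R6) follow from (A2) and the description of $\Phi(P)$ and
$\Phi(Q_j)$.

\section{Tethered webs}
\label{stether}

Call a word \emph{narrow} if its weight is $\sum n_i\alpha_i$ with integers
$n_i<M$.

\begin{theorem}\label{thnarrow}
\textup{(a)} Every module map $V_s\to V_t$ is the image of a linear
combination of webs whose slices have size at most $(h+1)(|s|+|t|)+|s|$.

\textup{(b)} Let $f:\emptyset\to s$ be a linear combination of webs whose
slices are narrow. If $\Phi(f)=0$, then $f=0$ in $\cS$.
\end{theorem}

The plan is to represent arbitrary vectors of $V_s$, and not only invariant
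ones, by webs with extra endpoints. All calculations take place in $\cS$.
Relation (R6) is used only in the last paragraph of the section.

A \emph{tethered web} on $s$ is a morphism $w:a\to bs$, for any words $a$ and
$b$, called its \emph{tethers}. Its \emph{level} is $\wt b$ and its
\emph{weight} is $\wt a-\wt b$. Let $B(s)$ be the quotient of
$\bigoplus_{a,b}\Hom_\cS(a,bs)$ that identifies $w$ with $(g'\ot1_s)wg$ for
all braids $g$ and $g'$. It is graded by level and weight. Braids on a tether
may thus be erased, and so may clasps.

A morphism $f:s\to t$ acts by $fw=(1_b\ot f)w$. If $w:a\to bs$ has weight
$\mu$ and $w':a'\to b's'$, define
$$w*w'=q^{-(b',\mu)}(1_b\ot\beta_{s,b'}\ot1_{s'})(w\ot w')\in B(ss').$$
By the braiding axioms, this product is well defined and associative, and
$(f\ot f')(w*w')=fw*f'w'$. Write $\eps(w)$ for $\eps(\Phi w)$. This is a map
$B(s)\to V_s$, and by (A2),
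$$\eps(fw)=\Phi(f)\eps(w),\qquad\eps(w*w')=\eps(w)\ot\eps(w').$$

We name three kinds of tethered webs. Let $\sv_s\in B(s)$ be $1_s$ with $b$
empty, let $\su_i\in B(i)$ be $\tau_i$ with $b=i$, and let
$x_i\in B(\emptyset)$ be $1_i$ with $b=i$. Their leading terms are $v_s$,
$u_i$, and $1$. We omit the $*$ next to $x_i$, and we put $x=x_1\cdots x_r$.

\begin{lemma}\label{lbasic}
Let $w\in B(s)$ have weight $\mu$. Then
\begin{equation}
\beta_{t,s}(\sv_t*w)=q^{(t,\mu)}\,w*\sv_t\label{epass}
\end{equation}
and $x_jw=wx_j$. If $w*\sv_j=0$, then $x_jw=0$.
\end{lemma}

\begin{proof}
Naturality gives $\beta_{t,bs}(1_t\ot w)=(w\ot1_t)\beta_{t,a}$. In $B(st)$
the two sides are $q^{(t,b)}\beta_{t,s}(\sv_t*w)$ and $q^{(t,a)}w*\sv_t$.
Likewise, in $B(s)$ the two sides of
$\beta_{bs,j}(w\ot1_j)=(1_j\ot w)\beta_{a,j}$ are $q^{(a,j)}wx_j$ and
$q^{(a,j)}x_jw$. Finally, $z\mapsto(1_b\ot\beta_{s,j})z$, with the new tether
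$bj$, is a well-defined map $B(sj)\to B(s)$. It sends $w*\sv_j$ to
$q^{(j,\mu)}wx_j$.
\end{proof}

\begin{lemma}\label{lF}
There are operators $F_i$ on each $B(s)$ that raise the level by $\omega_i$,
lower the weight by $\alpha_i$, and commute with $\eps$ and with the action of
morphisms. They satisfy $F_i\sv_j=\delta_{ij}\su_i$, $F_ix_j=0$, and
\begin{equation}
F_i(w*w')=F_iw*w'+q^{-(\alpha_i,\wt w)}\,w*F_iw'.\label{eleib}
\end{equation}
If the source of $w$ contains the letter $i$ exactly $p$ times, then
$F_i^{p+1}w=0$.
\end{lemma}

\begin{proof}
For a word $a$, put
$$\partial(a)=\sum_{a=a'ia''}q^{-(\alpha_i,a')}\,
\sv_{a'}*\su_i*\sv_{a''}\in B(a).$$
We claim that any braid $a\to\tilde a$ sends $\partial(a)$ to
$\partial(\tilde a)$. Since $c(\sv_j*\sv_k)=\sv_k*\sv_j$, it suffices to
treat the crossing $c$ on a word of two letters, one of which is $i$. By
\eqref{epass},
$$c(\sv_j*\su_i)=q_i^{-\delta_{ij}}\,\su_i*\sv_j.$$
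For $j\ne i$, the second relation of (R4) says that $c^2$ fixes
$\su_i*\sv_j$, so the claim holds for $ji$ and $ij$. The first relation of
(R4), read in $B(ii)$, says that
\begin{equation}
x_i\,\tau_i\sv_{N_i}=\sv_i*\su_i-q_i^{-1}\su_i*\sv_i.\label{etau}
\end{equation}
By (R3), $c$ multiplies the left side by $-q_i^{-2}$. Therefore
$$c(\su_i*\sv_i)=q_i^{-1}\sv_i*\su_i+(1-q_i^{-2})\,\su_i*\sv_i,$$
and $c$ fixes $\partial(ii)=\su_i*\sv_i+q_i^{-1}\sv_i*\su_i$. This proves the
claim.

There are no non-trivial braids on one strand, so $\partial(a)$ is a morphism
into $ia$, taken modulo braids on its source. For $w:a\to bs$ we may
therefore define
$$F_iw=q^{(\alpha_i,b)}(1_i\ot w)\,\partial(a),$$
with tether $ib$. By the claim, $F_i$ descends to $B(s)$. It plainly commutes
with morphisms. It commutes with $\eps$ by \eqref{elead}, since
$\eps(\partial(a))=F_iv_a$. It replaces one letter $i$ of the source by
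$N_i$, and it gives 0 if there is none; this proves the last assertion and the
formula for $F_i\sv_j$. The element $F_ix_i$ is a multiple of $\tau_i$ with
both outputs in the tether. There $\tau_i=c\tau_i=-q_i^{-2}\tau_i$, so it
vanishes.

For \eqref{eleib}, let $\mu=\wt w$ and substitute
$$\partial(aa')=\partial(a)\ot1_{a'}
+q^{-(\alpha_i+\omega_i,a)}(\beta_{a,i}\ot1_{a'})(1_a\ot\partial(a'))$$
into the definition of $F_i(w*w')$. The first term gives $F_iw*w'$. In the
second, slide $w$ through $\beta_{a,i}$, and replace the resulting
$\beta_{b,i}$ on the tether by $q^{(b,i)}$. We obtain
$$(1_b\ot\beta_{s,ib'}\ot1_{s'})\bigl(w\ot(1_i\ot w')\partial(a')\bigr)$$
times a power of $q$ with exponent
\begin{multline*}
(\alpha_i,bb')-(b',\mu)-(\alpha_i+\omega_i,a)+(\omega_i,b)\\
=-(\alpha_i,\mu)+\bigl[(\alpha_i,b')-(ib',\mu)\bigr].
\end{multline*}
The bracket is the exponent in the definition of $w*F_iw'$.
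\end{proof}

Let $G(s)\subseteq B(s)$ be the span of the products
$(y_1\sv_{s_1})*\cdots*(y_n\sv_{s_n})$, where the $y_k$ are monomials in the
$F_i$, and let $G(\emptyset)=\F\sv_\emptyset$. By \eqref{eleib}, $G(s)$ is
stable under the $F_i$. Its elements of weight $\wt s-\sum n_i\alpha_i$ have
level $\sum n_i\omega_i$.

\begin{lemma}\label{lG}
The map $\eps:G(s)\to V_s$ is onto, and $x$ annihilates its kernel.
\end{lemma}

\begin{proof}
Surjectivity is clear. The last assertion of Lemma~\ref{lF} gives
$F_i^{\delta_{ij}+1}\sv_j=0$. It also gives $S_{ij}\sv_j=F_i^p\su_j=0$, with
$p$ as in (A1), because $N_j$ contains the letter $i$ exactly $p-1$ times.

Now apply $S_{ij}$ to \eqref{epass} with $t=j$, using \eqref{eleib} and the
formula for $\Delta S_{ij}$. The right side becomes
$q^{(j,\mu)}S_{ij}w*\sv_j$. The left side becomes
$$q_j^{-1}\beta(\sv_j*S_{ij}w)=q_j^{-2}q^{(j,\mu)}S_{ij}w*\sv_j.$$
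Hence $S_{ij}w*\sv_j=0$, and $x_jS_{ij}w=0$ for every $w$ by
Lemma~\ref{lbasic}. Since $x$ commutes with the $F_i$, it follows from (A1)
that $y\mapsto x\,y\sv_j$ factors through $y\mapsto yv_j\in V_j$. Finally, $x$
may be moved to any factor of a product. So $z\mapsto xz$ factors through
$\eps$ on all of $G(s)$.
\end{proof}

If $\omega_j+\omega_{j^*}=\sum d_i\alpha_i$, put $X_j=\prod x_i^{d_i}$.

\begin{lemma}\label{lstable}
A braid $s\to t$ maps $G(s)$ onto $G(t)$. Moreover,
\begin{gather*}
xx_i\,\tau_iG(N_i)\subseteq xG(ii),\qquad
x\,\ccap_jG(jj^*)\subseteq\F xX_j,\\
X_j\,\ccup_j\sv_\emptyset\in G(j^*j).
\end{gather*}
\end{lemma}

\begin{proof}
By \eqref{eleib} and induction on the length of a monomial, $G(jk)$ is spanned
by the elements $y(\sv_j*w)$, with $y$ a monomial and $w\in G(k)$ homogeneous.
Similarly $G(kj)$ is spanned by the $y(w*\sv_j)$. By \eqref{epass}, $\beta$
matches these spanning sets up to non-zero scalars. This proves the first
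assertion. In particular, $P$ and $Q_j$ preserve the spaces $G$.

Let $z\in G(N_i)$. Then $\eps(Pz)=yv_{N_i}$ for some polynomial $y$ in the
$F$'s, so $xPz=x\,y\sv_{N_i}$ by Lemma~\ref{lG}. By (R3),
$$xx_i\,\tau_iz=xx_i\,\tau_iPz=x\,y(x_i\,\tau_i\sv_{N_i}),$$
and this lies in $xG(ii)$ by \eqref{etau}.

Next we show that $L_j\in G(j)$. In \eqref{eladder}, write $a=a_{k-1}$. The
tethered web $(1_i\ot P)(\tau_i\ot1_{a'})=P(\su_i*\sv_{a'})$ lies in $G(a)$ and
has weight $\wt a-\alpha_i$. That weight space of $G(a)$ is spanned by the
terms of $\partial(a)$, whose leading terms are linearly independent, so
$\eps$ is injective on it. Since $\Phi(P)(u_i\ot v_{a'})$ is a multiple of
$F_iv_a$, our tethered web is a multiple of $\partial(a)$. Thus $\ell_k$ is a
multiple of $F_i\ell_{k-1}$, and $L_j\in G(j)$ by induction.

Put $z_0=L_j*\sv_{j^*}\in G(jj^*)$. Relation (R5) says that
$\ccap_jz_0=X_j$. By (R2),
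$$X_j\,\ccup_j\sv_\emptyset=\ccup_j\,\ccap_jz_0
=\kappa(\omega_j)\,\beta^{-1}Q_jz_0\in G(j^*j).$$
Relation (R2) also gives $\ccap_jQ_j=\ccap_j$. Hence $\Phi(\ccap_j)$ has the
value 1 on $\eps(Q_jz_0)$, so this vector spans the image of $\Phi(Q_j)$. For
any $z\in G(jj^*)$, Lemma~\ref{lG} now shows that $xQ_jz$ is a multiple of
$xQ_jz_0$. Applying $\ccap_j$ gives $x\,\ccap_jz\in\F xX_j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thnarrow}]
(a) First let $s$ be empty, and let $y\in V_t$ be a non-zero invariant vector.
Choose $z\in G(t)$ of weight 0 with $\eps(z)=y$. It is represented by a
linear combination of webs $b\to bt$ made only of crossings and vertices
$\tau_i$, where $b$ has $|t|/2$ letters. Size never decreases along such a
web, so its slices have size at most $|b|+|t|$. Put $z'=(P_b\ot1)zP_b$. Then
$\Phi(z')=\Phi(P_b)\ot y$, since both are maps
$V(\wt b)\to V(\wt b)\ot V_t$ with leading term $y$. Therefore
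$\Phi(\cl z')=\kappa(\wt b)\,y$. The slices of $\cl z'$ have size at most
$2|b|+|t|\le(h+1)|t|$. In general, a module map $V_s\to V_t$ has the form
$(\Phi(\ccap_s)\ot1_t)(1_s\ot y)$ with $y\in V_{s^*t}$ invariant, and the bound
follows.

(b) For a narrow word $t$ of weight $\sum n_i\alpha_i$, let
$$H(t)=x_1^{M-n_1}\cdots x_r^{M-n_r}\,G(t)_0,$$
where the subscript denotes weight 0. Its elements have level $M\rho$. The
monomial is divisible by $x$, so $\eps$ is injective on $H(t)$ by
Lemma~\ref{lG}.

Suppose that a generator or crossing, tensored with identities, maps $t$ to
another narrow word $t'$. The monomial for $t'$ is the monomial for $t$
multiplied by $1$, $x_i^{-1}$, $X_j$, or $X_j^{-1}$, according as the map is a
crossing, $\tau_i$, $\ccap_j$, or $\ccup_j$. In each case,
Lemma~\ref{lstable} says that $H(t)$ is mapped into $H(t')$. Starting from
$x^M\in H(\emptyset)$, we find that $fx^M=1_m\ot f$ lies in $H(s)$. Its
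leading term is $\Phi(f)(1)=0$. Hence $1_m\ot f=0$ in $B(s)$.

By (R6), and because $P_m$ commutes with braids, $gP_m=P_m=P_mg$ for all
braids $g:m\to m$. In particular $P_m^2=P_m$. Given $w:a\to bs$ of level
$M\rho$ and weight 0, choose braids $g:m\to a$ and $g':b\to m$, and form
$\cl\bigl((P_mg'\ot1)\,w\,gP_m\bigr)$. This does not depend on the choices,
so it defines a linear map from that graded piece of $B(s)$ to
$\Hom_\cS(\emptyset,s)$. It sends $1_m\ot f$ to $\kappa(M\rho)f$. Thus $f=0$.
\end{proof}

\section{Reduction to three strands}
\label{sthree}

In this section, $\cC$ is any $\F$-linear, strict, braided monoidal category
whose objects are the words, and $\Phi:\cC\to\cA$ is a strict braided monoidal
functor that is the identity on objects. Braids, $\theta$, and clasps are
defined in $\cC$ as before.

Suppose that $\cC$ is generated by crossings and a set of \emph{vertices}.
Each vertex is either \emph{rising}, $y:t\to ij$, or \emph{falling},
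$y':ij\to t$, where $\wt t\prec\omega_i+\omega_j$. There are \emph{enough
vertices} if, for all $i$ and $j$, some linear combination $e_{ij}$ of
compositions $yy'$ satisfies
$$\Phi(e_{ij})=1-\Phi(P_{ij}).$$
A \emph{diagram} is a composition of vertices and crossings, each tensored
with identities. A \emph{three-strand relation} is a linear combination of
diagrams, killed by $\Phi$, whose slices all have weight $\preceq\lambda$ for
one sum $\lambda$ of at most three fundamental weights. (A slice of lower
weight may have more than three letters.)

\begin{theorem}\label{ththree}
If $\cC$ has enough vertices and every three-strand relation vanishes in
$\cC$, then $\Phi$ is an isomorphism.
\end{theorem}

We assume these hypotheses in the next two lemmas. They imply that
\begin{equation}
c^{\pm2}-1=(c^{\pm2}-1)\,e_{ij}.\label{eskein}
\end{equation}
The element $1-P_t$ lies in the augmentation ideal of the pure braid group,
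and that group is generated by conjugates of squares of crossings. So
\eqref{eskein} gives
\begin{equation}
1-P_t=\sum_kA_kB_k,\qquad B_k:t\to t_k,\quad A_k:t_k\to t,\quad
\wt t_k\prec\wt t,\label{elower}
\end{equation}
where $A_k$ and $B_k$ are multiples of diagrams whose slices have weight
$\preceq\wt t$.

\begin{lemma}\label{lfull}
Every module map $f:V_s\to V_t$ is the image of a linear combination of
diagrams in which each slice has weight $\preceq\wt s$ or $\preceq\wt t$.
\end{lemma}

\begin{proof}
Omitting $\Phi$, write $f=P_tfP_s+(1-P_t)f+P_tf(1-P_s)$. The first term is
zero or a multiple of a clasp. The second is $\sum A_k(B_kf)$ by
\eqref{elower}, and the lemma holds for $B_kf$ by induction on $|s|+|t|$. The
third is treated in the same way.
\end{proof}

A \emph{peak} is a diagram $y'gy$ consisting of a rising vertex, a braid on
any number of strands, and a falling vertex. Let $n$ be the size of the slices
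of $g$. Call a morphism \emph{low} if it is a linear combination of diagrams
whose slices all have size less than $n$.

\begin{lemma}\label{lpeak}
Every peak is low.
\end{lemma}

\begin{proof}
Suppose first that $y$, $g$, and $y'$ involve at most three adjacent strands
of the middle slices. Remove the other strands and apply Lemma~\ref{lfull} to
the image of what remains. The difference between the two expressions is a
three-strand relation, so the peak is low. Call this the local case.

In general, regard the letters of a word $s$ of size $n$ as punctures in
convex position in a disk, and regard braids as mapping classes. An
\emph{arc} is a simple arc between two punctures, up to isotopy, and a
\emph{chord} is a straight arc. Given an arc $\gamma$, choose a braid
$g:s'\to s$ that carries the chord between some consecutive positions $p$ and
$p+1$ to $\gamma$. Define
$$\Up(\gamma)=\operatorname{span}\{gyf\},\qquad
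\Dn(\gamma)=\operatorname{span}\{fy'g^{-1}\},$$
where $y$ and $y'$ are rising and falling vertices at these positions and $f$
is low.

These spaces do not depend on the choice of $g$. Two choices differ by a power
of the crossing of the two strands and by a braid in which the two strands run
parallel. The latter slides through the vertex and becomes low. For the
former, we have the relations $c^{\pm1}y=e\,c^{\pm1}y$ and
$y'c^{\pm1}=y'c^{\pm1}e$, with $e$ the appropriate $e_{ij}$, and the peaks on
their right sides are low by the local case.

Call a pair of arcs $(\delta,\gamma)$ \emph{good} if
$\Dn(\delta)\Up(\gamma)$ consists of low morphisms. We must show that
$(\delta,\gamma)$ is good whenever $\delta$ is a chord. There are three
basic observations.
\begin{itemize}
\item[1.] Disjoint arcs form a good pair. One braid straightens both, and the
falling vertex can then be applied before the rising one.
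\item[2.] Arcs in a disk with at most three punctures form a good pair. After
we straighten that disk, this is the local case.
\item[3.] Let $T_\eta$ be the full twist about an arc $\eta$. By
\eqref{eskein}, $T_\eta^{\pm1}-1$ lies in the span of $\Up(\eta)\Dn(\eta)$.
Hence, if $(\eta,\gamma)$ is good,
$$\Up(T_\eta^{\pm1}\gamma)=T_\eta^{\pm1}\Up(\gamma)
\subseteq\Up(\gamma)+\Up(\eta).$$
\end{itemize}

We claim that any two chords form a good pair. By 1 and 2, we may assume that
$\gamma=p_1p_3$ and $\delta=p_2p_4$ cross. Let $\eta$ be the chord $p_1p_2$.
Let $\gamma'$ be the arc from $p_1$ to $p_3$ that runs just outside the
triangle $p_1p_2p_3$, along its sides $p_1p_2$ and $p_2p_3$. Then
$\gamma=T_\eta^{\pm1}\gamma'$, and $(\eta,\gamma')$ is good by 2. So
$\Up(\gamma)\subseteq\Up(\gamma')+\Up(\eta)$ by 3. The pair
$(\delta,\gamma')$ is good by 1, and $(\delta,\eta)$ is good by 2. This
proves the claim.

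By the claim and 3, the sum of the spaces $\Up(\gamma)$ over all chords is
stable under full twists about chords and their inverses. These twists
generate the pure braid group, and every arc is the image of a chord under a
pure braid. The sum therefore contains $\Up(\gamma)$ for every arc $\gamma$,
and the lemma follows from the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ththree}]
By Lemma~\ref{lfull}, $\Phi$ is full. The same lemma lifts the duality maps,
and their zigzag identities are three-strand relations. It thus suffices to
show that $f:\emptyset\to t$ vanishes if $\Phi(f)=0$.

Suppose that the largest slices of a diagram in $f$ have size $n>|t|$. Each
maximal run of such slices is the middle of a peak, so Lemma~\ref{lpeak}
removes them all. Repeating this, we may assume that all slices of $f$ have
size at most $|t|$. If $t$ is empty, $f$ is then a scalar, and so $f=0$.

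We continue by induction on $|t|$. Each $B_kf$ in \eqref{elower} is killed by
$\Phi$ and hence vanishes. Thus $f=P_tf$. The last vertex of each diagram in
$f$ must be rising, so the diagram is $gyf'$, with $g$ a braid,
$f':\emptyset\to t'$, and $\wt t'\prec\wt t$. Now $\theta$ commutes with each
vertex, by a three-strand relation. Since
$\theta_{ab}=\beta_{b,a}\beta_{a,b}(\theta_a\ot\theta_b)$, it commutes with all
diagrams. Write $P_t=\pi(\theta_t)$, where the polynomial $\pi$ vanishes at
$q^{C(\nu)}$ for all dominant $\nu\prec\wt t$. Then
$$P_t\,gyf'=gy\,\pi(\theta_{t'})f'.$$
Since $\Phi(\pi(\theta_{t'}))=0$, induction gives $\pi(\theta_{t'})f'=0$.
Therefore $f=P_tf=0$.
\end{proof}

We can now finish the proof of the main result.

\begin{proof}[Proof of Theorem~\ref{thmain}]
Decompose each $V_i\ot V_j$ into irreducibles. Every summand $V(\nu)$ other
than the highest is also a summand of $V_t$, for a word $t$ of weight $\nu$.
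The projection onto it therefore factors as $V_{ij}\to V_t\to V_{ij}$. Lift
both factors to $\cS$ by Theorem~\ref{thnarrow}(a). As $|t|<|ij|\le2h$, the
lifts have slices of size at most $4h^2+6h$. Declare these lifts, together
with the $\tau_i$, cups, and caps, to be the vertices of $\cS$. They generate
$\cS$ along with the crossings, and there are enough of them.

Let $f:s\to t$ be a three-strand relation. Its slices have size at most $3h$.
Expand its vertices into webs and form $(1_{s^*}\ot f)\,\ccup_s$. The slices
of the resulting webs have size at most
$$3h+(4h^2+6h)+3h=4h(h+3)<2M.$$
Their weights lie in the root lattice, because the source is empty. So they
are narrow, and $(1\ot f)\,\ccup_s=0$ by Theorem~\ref{thnarrow}(b). By (R1),
$f=0$. Theorem~\ref{ththree} now applies.
\end{proof}

\section{Applications and problems}

\subsection{Clasped spiders}

By Theorem~\ref{thmain}, every $P_s$ is idempotent in $\cS$, and it is the
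internal clasp of type $s$ in the sense of \cite{K}. The clasped web space
$$(P_{t_1}\ot\cdots\ot P_{t_k})\Hom_\cS(\emptyset,t_1\ldots t_k)$$
is isomorphic to $\Inv(V(\wt t_1)\ot\cdots\ot V(\wt t_k))$. Adjoining direct
sums and summands to $\cS$ gives the category of all $U_q(\g)$-modules.
Consequently, any solution of (R1)--(R6) in an additive, idempotent-complete,
$\F$-linear braided monoidal category extends to a braided monoidal functor
defined on all modules.

\subsection{Shorter relations}

The word $m$ is long. For $E_8$ we have $h=270$, and our bound requires
$M>147420$. If closed formulas for the coefficients are not required, the
long relation can be avoided.

\begin{corollary}
For every $\g$, the spider $\cA$ is presented, as a braided monoidal category,
by finitely many vertices and finitely many three-strand relations.
\end{corollary}

\begin{proof}
Take as vertices the maps $V_{ij}\to V_t$ and $V_t\to V_{ij}$ in the last
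proof. By Theorem~\ref{ththree}, the three-strand relations are complete. For
each of the finitely many weights $\lambda$ in their definition, the diagrams
with slices $\preceq\lambda$ are the paths in a finite quiver. The kernel of
$\Phi$ has finite codimension in the path algebra, so it is a finitely
generated ideal.
\end{proof}

It remains open how small $M$ can be made, and whether (R6) follows from
(R1)--(R5). It would also be interesting to derive planar, trivalent
presentations in types $D$, $E$, and $F_4$. By Theorem~\ref{ththree}, once such
a candidate is braided and has enough vertices, only its three-strand relations
need to be checked. Finally, the problem of finding rotation-invariant web
bases for all $\g$ is untouched by our methods.

\begin{thebibliography}{99}

\bibitem{AHT} M. Alqady, D. He, and D. Tubbenhauer, \emph{Presentations for
categories of crystals}, arXiv:2606.02249.

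\bibitem{APW} H. H. Andersen, P. Polo, and K. Wen, \emph{Representations of
quantum algebras}, Invent. Math. \textbf{104} (1991), 1--59.

\bibitem{BER} E. Bodish, B. Elias, and D. E. V. Rose, \emph{Type $B$ webs},
arXiv:2607.13252.

\bibitem{BERT} E. Bodish, B. Elias, D. E. V. Rose, and L. Tatham,
\emph{Type $C$ webs}, arXiv:2103.14997.

\bibitem{BW} E. Bodish and H. Wu, \emph{Webs for the quantum orthogonal
group}, arXiv:2309.03623.

\bibitem{CKM} S. Cautis, J. Kamnitzer, and S. Morrison, \emph{Webs and quantum
skew Howe duality}, Math. Ann. \textbf{360} (2014), 351--390.

\bibitem{CP} V. Chari and A. Pressley, \emph{A guide to quantum groups},
Cambridge University Press, 1994.

\bibitem{E} B. Elias, \emph{Light ladders and clasp conjectures},
arXiv:1510.06840.

\bibitem{EN} P. Etingof and S. Neshveyev, \emph{Relations in quantized
function algebras}, arXiv:1709.01278.

\bibitem{J} J. C. Jantzen, \emph{Lectures on quantum groups}, Graduate Studies
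in Mathematics 6, Amer. Math. Soc., 1996.

\bibitem{KL} D. Kazhdan and G. Lusztig, \emph{Tensor structures arising from
affine Lie algebras, III and IV}, J. Amer. Math. Soc. \textbf{7} (1994),
335--381 and 383--453.

\bibitem{K} G. Kuperberg, \emph{Spiders for rank 2 Lie algebras}, Comm. Math.
Phys. \textbf{180} (1996), 109--151.

\bibitem{NT} S. Neshveyev and L. Tuset, \emph{Notes on the Kazhdan--Lusztig
theorem on equivalence of the Drinfeld category and the category of
$U_q\g$-modules}, Algebr. Represent. Theory \textbf{14} (2011), 897--948.

\bibitem{SW} A. Savage and B. W. Westbury, \emph{Quantum diagrammatics for
$F_4$}, J. Pure Appl. Algebra \textbf{228} (2024).

\end{thebibliography}
\end{document}
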